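\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\def\C{{\bf C}}
\def\cO{\mathscr{O}}
\def\hk{hyper-K\"ahler}
\def\eps{\varepsilon}
\DeclareMathOperator{\KKK}{K3}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\OG}{OG6}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[lemm]{Remark}

\title{On the second Betti number of hyper-K\"ahler sixfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact \hk\ sixfold is either a deformation of the Hilbert cube of a K3 surface or has second Betti number at most $10$. The proof applies the Hodge--Riemann relations for hyperholomorphic bundles to cubic expressions in the Atiyah class and in classes of Hodge types $(1,1)$ and $(3,1)$.
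\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Only three deformation types of \hk\ sixfolds are known: $\KKK^{[3]}$, $\Kum_3$, and $\OG$, with second Betti numbers $23$, $7$, and $8$. Whenever a geometric construction produces a \hk\ sixfold, one has to decide whether it belongs to one of them.

For EPW cubes, this was done in \cite{ikkr} by a degeneration argument. Rizzo then constructed in \cite{riz} projective \hk\ resolutions of EPW cubes with isolated singularities. They are of $\KKK^{[3]}$-type because they deform to smooth EPW cubes, although the very general one is not birational to any smooth moduli space of stable sheaves on a K3 surface. One would like a criterion that does not depend on the construction.

In dimension $4$, Guan proved in \cite{guan} that $b_2\le 8$ or $b_2=23$. In dimension $6$, after conditional results in \cite{saw, kl}, the following is known.

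\begin{theo}[{\cite[Theorem~1.1]{fwwz}, \cite[Theorem~1.1]{fwz}}]\label{theo:known}
Let $X$ be a compact irreducible \hk\ sixfold. Then $b_2(X)\le 23$, and if $b_2(X)=23$, the manifold $X$ is of $\KKK^{[3]}$-type.
\end{theo}

These works leave open all the values $9\le b_2(X)\le 22$, except when $c_2(X)$ is a polynomial in classes of degree $2$ (\cite[Theorem~1.3]{fwwz}). Our main result is the following.

\begin{theo}\label{theo:main}
There is no compact irreducible \hk\ sixfold $X$ with $11\le b_2(X)\le 22$. Hence every such sixfold with $b_2(X)\ge 11$ is of $\KKK^{[3]}$-type.
\end{theo}

This falls short of the exact analogue of Guan's theorem: we do not exclude the two values $9$ and $10$ (see Remark~\ref{rema:910}).

Throughout the paper, $X$ is a compact irreducible \hk\ sixfold and we set
$$
t\coloneqq h^{1,1}(X)=b_2(X)-2,\qquad m\coloneqq h^{3,1}(X)-h^{1,1}(X).
$$
The proof has three steps.
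\begin{enumerate}
\item[(a)] If $m\ge1$, then
$$
\frac{3(m+14)}{2(m+39)}\le \int_X\sqrt{\td_X}\le \frac{16}{23},
$$
with equality on the left for the types $\KKK^{[3]}$ and $\OG$. In particular, $m\le7$.
\item[(b)] An explicit symmetric matrix of size $m+3$, whose entries are controlled by $t$ and the Chern numbers of $X$, is positive semidefinite.
\item[(c)] For $9\le t\le 20$, this contradicts the Riemann--Roch formula for $\chi(X,\Omega^1_X)$.
\end{enumerate}

Item~(a) is Corollary~\ref{coro:a}. It uses a feature of dimension $6$, namely that there are no primitive $4$-forms. Item~(b) is Theorem~\ref{theo:gram}. The matrix is the Gram matrix of $m+3$ classes in $H^3(X,V)$, where $V$ is the tensor bundle with highest weight $(3,1,1)$. The intersection form on this space is only known to be definite on the primitive part, so the delicate point is to show that our classes are primitive (Proposition~\ref{prop:prim}). Item~(c) is a short computation, done in Section~\ref{sec:proof}.

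We use the calculus of Rozansky--Witten classes (\cite{rw, kap, rowi}) and Verbitsky's Hodge theory for hyperholomorphic bundles (\cite{ver}); both are recalled in Section~\ref{sec:tensors}. Rozansky--Witten classes were used to prove inequalities between characteristic numbers in \cite{hs, jia, bs}, and Hodge--Riemann relations on $X$ and on its projectivized cotangent bundle were used to bound $b_2$ in \cite{bs} and \cite{fwwz}. Expanding the same product in several ways and using positivity is also the principle of the bootstrap bounds of \cite{bh}. Appendix~\ref{appendix} translates our invariants into Chern numbers.

\section{Cohomology of tensor bundles}\label{sec:tensors}

\subsection{Index notation}
We fix a \hk\ metric on $X$, with holomorphic symplectic form $\sigma$, and use $\sigma$ to identify $T\coloneqq T_X$ with $\Omega^1_X$. A \emph{$k$-tensor of degree $j$} is an element of $H^j(X,T^{\otimes k})$, where $j+k$ is even.

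As in \cite{kap, rowi}, we consider $T$ as an odd object, so that permutations of the factors of $T^{\otimes k}$ act with their sign. Then $\sigma$ becomes a nondegenerate \emph{symmetric} form, which we denote by~$\delta$, and tensors are morphisms $\cO_X\to T^{\otimes k}$ in a symmetric monoidal category. They can therefore be multiplied, permuted, and contracted with the usual index notation of a Euclidean space, with no additional signs, the dimension being
$$
\delta_{aa}=-6 .
$$
Repeated indices are contracted. The words ``symmetric'' and ``antisymmetric'' always refer to this notation. Thus a symmetric $k$-tensor has values in $\bigwedge^kT$, and an antisymmetric one has values in $\Sym^kT$. A tensor is \emph{traceless} if the contraction of any two of its indices vanishes. We view $2$-tensors $S$ as matrices, and we write $S_ru$ for the result of letting $S$ act on the $r$-th index of $u$. For two $k$-tensors, we set
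$$
\pr uv\coloneqq u_{a_1\dots a_k}v_{a_1\dots a_k}\in H^\bullet(X,\cO_X)=\C[\bar\sigma]/(\bar\sigma^4).
$$

The Atiyah class of $T$ is a nonzero antisymmetric $3$-tensor $f$ of degree $1$ (\cite{kap}). We set $\Theta\coloneqq\pr ff\in H^2(X,\cO_X)$.

\subsection{Hodge--Riemann relations}
A $k$-tensor $u$ of degree $j\le3$ is \emph{primitive} if $\bar\sigma^{4-j}u=0$. By Serre duality, this means that $\pr uv=0$ for all $k$-tensors $v$ of degree $j-2$. Holomorphic tensors on $X$ are parallel, hence a tensor of degree $2$ is primitive if and only if it has no component in a trivial representation of the holonomy group. This is the case when it is traceless and $k>0$.

\begin{prop}\label{prop:HR}
The spaces of tensors have real structures, compatible with products, permutations, and contractions, for which $\delta$ and a nonzero multiple of $f$ are real. Replace $f$ with this multiple. Then $\Theta\neq0$ and, for every nonzero real primitive $k$-tensor $u$ of degree $j\le 3$,
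$$
(-1)^{(j+k)/2}\,\pr uu/\Theta^j>0 .
$$
\end{prop}

\begin{proof}
The bundles $T$ and $\Lambda^{0,1}$ have parallel quaternionic structures. For $j+k$ even, these induce a parallel antilinear involution $\kappa$ of $\Lambda^{0,j}\otimes T^{\otimes k}$, which is multiplicative and fixes $\sigma$ and~$\bar\sigma$. The bundle $T^{\otimes k}$ is hyperholomorphic. By \cite[Section~4]{ver}, the operator $\bar\partial$ and its conjugate by $\kappa$ have the same Laplacian, and this Laplacian commutes with the product by $\bar\sigma$ and with its adjoint. Hence $\kappa$ commutes with harmonic projection, so it acts on cohomology and preserves cup products. Moreover, a class is primitive if and only if its harmonic representative is primitive at each point.

The class $f$ is represented by the curvature, which is harmonic by the Bianchi identity and Ricci-flatness. The curvature is a real section of the irreducible bundle $\Sym^4T$. Since the real structure of an irreducible representation is unique up to a phase, a multiple of $f$ is fixed by $\kappa$.

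At a point of $X$, consider the quadratic form $u\mapsto\pr uu\bar\sigma^{3-j}/\bar\sigma^3$ on the real primitive elements of $\Lambda^{0,j}\otimes T^{\otimes k}$. It is a tensor product of nonzero invariant forms on irreducible representations, so it is proportional to the metric, hence definite. Let $\eps(j,k)$ be its sign. Replacing $u$ with $u\otimes\delta$ multiplies $\pr uu$ by $-6$, so $\eps(j,k+2)=-\eps(j,k)$. Write $\Lambda^{0,1}$ as an orthogonal sum of quaternionic lines $\ell_1,\ell_2,\ell_3$, and choose nonzero real elements $u_i\in\ell_i\otimes T$. The product $u_1\otimes\dots\otimes u_j$ is primitive with square $\prod\pr{u_i}{u_i}$, so $\eps(j,j)=\eps(1,1)^j$.

Integrating over $X$, we first obtain that $\Theta/\bar\sigma$ is nonzero with sign $\eps(1,3)=-\eps(1,1)$. We then obtain that $\pr uu/\Theta^j$ has sign $(-1)^j(-1)^{(k-j)/2}$.
\end{proof}

From now on, we omit the powers of $\Theta$ that make formulas homogeneous; in other words, \emph{we set $\Theta=1$}. All our expressions have degree at most $6$, so complete contractions of real tensors are real numbers.

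\subsection{The Atiyah class}
Define matrices $F_a$ and a symmetric $2$-tensor $B$ by
$$
(F_a)_{ij}\coloneqq f_{aij},\qquad B\coloneqq -F_eF_e,\qquad\text{so that}\quad B_{ab}=f_{aij}f_{bij},
$$
and let $\Omega_{rs}\coloneqq (F_e)_r(F_e)_s$ act on the indices $r\ne s$ of a tensor. The Atiyah class is functorial and compatible with tensor products, and that of $\cO_X$ vanishes. Hence \emph{every} $k$-tensor $u$ is invariant (\cite{kap, rowi}):
\begin{equation}\label{eqn:inv}
\textstyle\sum_{r=1}^k(F_e)_ru=0 .
\end{equation}

\begin{lemm}\label{lemm:lie}
The following identities hold.
\begin{itemize}
\item[\rm(a)] $[F_a,F_b]=-f_{abe}F_e$; equivalently, $f_{eai}f_{ebj}-f_{eaj}f_{ebi}=f_{eab}f_{eij}$.
\item[\rm(b)] If $\alpha$ is a $1$-tensor, $F_e\alpha=0$. Every $2$-tensor $S$ commutes with $F_e$. If $S$ is symmetric, $S_1f=S_2f=S_3f$ is an antisymmetric tensor, denoted by $Sf$. If $S$ is antisymmetric, $F_eS=0$.
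\item[\rm(c)] $\tr(F_aF_bF_c)=\frac12(Bf)_{abc}$; equivalently, $F_eF_aF_e=-\frac12BF_a$.
\item[\rm(d)] $B_su=\sum_{r\neq s}\Omega_{rs}u$. If $u$ is a $3$-tensor, $\Omega_{12}u=\frac12(B_1+B_2-B_3)u$.
\end{itemize}
\end{lemm}

\begin{proof}
Item~(a) and the first two statements of (b) are \eqref{eqn:inv} for $f$, $\alpha$, and $S$. If $S^t=\pm S$, we obtain $S_rf=\pm S_sf$ for all $r\ne s$, which gives the rest of (b). Transposition shows that $\tr(F_aF_bF_c)=\frac12\tr([F_a,F_b]F_c)$, whence (c). For (d), apply $(F_e)_s$ to \eqref{eqn:inv}.
\end{proof}

We have $\tr B=1$. We define real numbers $x$ and $y$ by
$$
\tr(B^2)=-\frac x6,\qquad \tr(B^3)=\frac y{36}.
$$
We show in Appendix~\ref{appendix} that
\begin{equation}\label{eqn:RR}
(2-x)\int_X\sqrt{\td_X}=1,\qquad -(2-x)\chi(X,\Omega^1_X)=240-696x+576y .
\end{equation}
Since $h^{1,5}=h^{1,1}$ and $h^{1,4}=h^{1,2}$, we also have
\begin{equation}\label{eqn:chi}
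-\chi(X,\Omega_X^1)=3t+m-2h^{1,2}(X)\le 3t+m .
\end{equation}
This bounds $y$ from above. Our goal is to bound it from below.

\section{Classes of types $(1,1)$ and $(3,1)$}

\subsection{Classes of type $(1,1)$}
Choose a real basis $\alpha^1,\dots,\alpha^t$ of $H^1(X,T)$ that is orthogonal, with $\pr{\alpha^r}{\alpha^r}=-1$. The matrix $P\coloneqq-\sum_r\alpha^r\otimes\alpha^r$ satisfies $P^2=P$, $\tr P=t$, and $PB=0$. Set
$$
\beta\coloneqq\frac t{6(t+6)},\qquad B^\circ\coloneqq B+\frac16\delta,\qquad Q\coloneqq\frac1{t+6}P+\beta\delta .
$$
The tensors $B^\circ$ and $Q$ are real, symmetric, and traceless, and
\begin{equation}\label{eqn:Q}
QB=\beta B,\qquad \tr(Q^2)=\tr(QB^\circ)=\beta,\qquad \tr(B^\circ B^\circ)=\tr(B^\circ B)=\frac{1-x}6 .
\end{equation}
Proposition~\ref{prop:HR}, applied to $B^\circ-Q$, gives
\begin{equation}\label{eqn:BS}
\beta\le\frac{1-x}6,\qquad\text{that is,}\qquad x\le\frac6{t+6}.
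\end{equation}
This is the inequality of Beckmann and Song (\cite[Propositions~2.3 and~2.4]{bs}).

\subsection{Classes of type $(3,1)$}
We have $\bigwedge^3T=T\oplus\bigwedge^3_0T$. The space $H^1(X,\bigwedge_0^3T)$ of symmetric traceless $3$-tensors of degree $1$ therefore has dimension $m$. We fix a real orthonormal basis of this space.In what follows, $d$ and $d'$ are elements of this basis, possibly equal. We set
$$
Y_{ab}\coloneqq d_{aij}d'_{bij},\qquad K_{ab,ij}\coloneqq d_{abe}d_{ije},\qquad K'_{ab,ij}\coloneqq d'_{abe}d'_{ije}.
$$

\begin{lemm}\label{lemm:d}
We have
\begin{equation}\label{eqn:quartic}
K_{ab,ij}+K_{ai,bj}+K_{aj,bi}=\tfrac1{12}(\delta_{ab}\delta_{ij}+\delta_{ai}\delta_{bj}+\delta_{aj}\delta_{bi}).
\end{equation}
If $d=d'$, then $Y=-\frac16\delta$. If $d\ne d'$, then $Y$ is antisymmetric and the total symmetrization of $d_{abe}d'_{ije}$ vanishes. Moreover,
\begin{equation}\label{eqn:triangle}
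d_{aie}f_{kij}d'_{bje}=\begin{cases}-\frac1{12}f_{kab}&\text{if }d=d',\\ 0&\text{if }d\neq d'.\end{cases}
\end{equation}
\end{lemm}

\begin{proof}
As representations of $\Sp(6,\C)$, we have $\bigwedge^4T\simeq\bigwedge^2T\simeq\bigwedge^2_0T\oplus\C$. The tensor square of $\bigwedge^3_0T$ is the sum of irreducible representations of dimensions $1$, $21$, $84$, and $90$, so it does not contain $\bigwedge^2_0T$. Hence the symmetrizations of $Y$ and of $d_{abe}d'_{ije}$ are multiples of those of $\delta$ and of $\delta\otimes\delta$. Taking traces gives the coefficients.

By \eqref{eqn:inv} for $d'$, the left side of \eqref{eqn:triangle} equals $-\frac12(F_k)_{bn}Y_{an}$. We conclude with Lemma~\ref{lemm:lie}(b).
\end{proof}

Set $K''_{ab,ij}\coloneqq d'_{abe}B_{eg}d'_{ijg}$. For $L=K',\ K'',\ B_1K'$, numbered $r=0,1,2$, we define
$$
\nu_r\coloneqq K_{ab,ij}L_{ab,ij},\qquad \theta_r\coloneqq K_{ai,bj}L_{ab,ij}.
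$$
The contraction $\theta_0$ follows the edges of a tetrahedron with vertices $d,d,d',d'$. In $\theta_1$, the matrix $B$ is inserted on the edge joining the two copies of $d'$. In $\theta_2$, it is inserted on any one of the four edges joining $d$ to $d'$.

\begin{lemm}\label{lemm:values}
These numbers have the following values.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
&\nu_0&\nu_1&\nu_2&\theta_1&\theta_2\\ \hline
d=d'&-\frac16&\frac1{36}&\frac1{36}&-\frac1{36}&-\frac1{36}\\
d\neq d'&\frac1{18}&0&-\frac1{72}&-\frac1{72}&-\frac1{144}
\end{array}
$$
\end{lemm}

\begin{proof}
Contracting \eqref{eqn:quartic} with $L$ gives
$$
\nu_0+2\theta_0=\tfrac16,\qquad \nu_1+2\theta_1=\nu_2+2\theta_2=-\tfrac1{36}.
$$
If $d=d'$, the $\nu_r$ are computed directly from $Y=-\frac16\delta$. If $d\ne d'$, we have $BY=YB=0$, hence $\nu_1=0$. Contracting the six terms of the symmetrization of $d_{abe}d'_{ije}$ with $d_{abg}d'_{ijg}$ and with $(B_1d)_{abg}d'_{ijg}$, we obtain
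$$
-\tfrac16-\nu_0+4\theta_0=0,\qquad \tfrac1{36}-\nu_2+2\theta_1+2\theta_2=0 .
$$
These equations determine all the values.
\end{proof}

We now compare the tensors $K$ with the $4$-tensor $N_{ab,ij}\coloneqq(N_{ab})_{ij}$, where
$$
N_{ab}\coloneqq-\tfrac12(F_aF_b+F_bF_a).
$$
On a symmetric pair of indices, contraction with $N$ is the operator $\Omega$. By Lemma~\ref{lemm:lie}(c),
\begin{equation}\label{eqn:N}
N_{aa,ij}=B_{ij},\qquad N_{ab,aj}=-\tfrac12B_{bj},\qquad N_{ab}N_{ab}=\tfrac34B^2 .
\end{equation}

\begin{prop}\label{prop:bessel}
One has $\displaystyle x\ge\frac{4m+6}{3m+42}$.
\end{prop}

\begin{proof}
For a symmetric matrix $S$, set
$$
\rho(S)_{ab,ij}\coloneqq2S_{ab}\delta_{ij}+2\delta_{ab}S_{ij}-S_{ai}\delta_{bj}-S_{aj}\delta_{bi}-S_{bi}\delta_{aj}-S_{bj}\delta_{ai}.
$$
Then $\pr N{\rho(S)}=6\tr(SB)$, and the tensors
\begin{align*}
N^\circ&\coloneqq N+\tfrac1{16}\rho(B^\circ)-\tfrac1{168}\rho(\delta),\\
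K^\circ_{ab,ij}&\coloneqq K_{ab,ij}-\tfrac1{84}\delta_{ab}\delta_{ij}-\tfrac1{28}(\delta_{ai}\delta_{bj}+\delta_{aj}\delta_{bi})
\end{align*}
are traceless. By Lemma~\ref{lemm:lie}(d), we have $\pr NK=\pr d{\Omega_{12}d}=\frac12\pr d{B_1d}=-\frac1{12}$. Therefore,
\begin{gather*}
\pr{N^\circ}{N^\circ}=-\tfrac x8+\tfrac{1-x}{16}-\tfrac1{28}=-\tfrac3{16}\bigl(x-\tfrac17\bigr),\\
\pr{N^\circ}{K^\circ}=-\tfrac1{12}+\tfrac1{42}=-\tfrac5{84},\qquad \pr{K^\circ}{K'^\circ}=\nu_0-\tfrac1{14}.
\end{gather*}
The sum $\Sigma$ of the $m$ tensors $K^\circ$ thus satisfies $\pr\Sigma\Sigma=-m(m+14)/63$. The square of $N^\circ-\frac{15}{4(m+14)}\Sigma$ is then $-\frac3{16}\bigl(x-\frac{4m+6}{3m+42}\bigr)$, and it is nonpositive by Proposition~\ref{prop:HR}.
\end{proof}

\subsection{Contractions of $d$ with matrices}
For a symmetric $2$-tensor $S$ of degree $2$, define a $1$-tensor of degree $3$ by $(v_S)_e\coloneqq S_{ab}d_{abe}$. By Lemma~\ref{lemm:d},
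\begin{equation}\label{eqn:SS}
\begin{gathered}
\pr{S_1d}{S'_1d}=-\tfrac16\tr(SS'),\\
\pr{v_S}{v_{S'}}+2\pr{S_1d}{S'_2d}=\tfrac1{12}\tr(S)\tr(S')+\tfrac16\tr(SS').
\end{gathered}
\end{equation}

\begin{prop}\label{prop:v}
One has
$$
\pr{B_1d}{B_1d}=\frac x{36},\qquad\pr{B_1d}{B_2d}=\frac{13x}{216},\qquad\pr{v_B}{v_B}=\frac{9-16x}{108}.
$$
Moreover, $x\le\frac9{16}$ and $|\pr{v_Q}{v_B}|\le\frac\beta6\sqrt{9-16x}$.
\end{prop}

\begin{proof}
Let $b$ and $b'$ be the first two numbers. The value of $b$ is given by \eqref{eqn:SS}. To find $b'$, we contract \eqref{eqn:quartic} with $\tr(F_aF_bF_iF_j)$. By Lemma~\ref{lemm:lie},
\begin{align*}
K_{ab,ij}\tr(F_aF_bF_iF_j)&=\pr{\Omega_{12}d}{\Omega_{12}d}=\tfrac14(3b-2b'),\\
K_{ab,ij}\tr(F_a[F_i,F_b]F_j)&=-\tfrac12\pr{B_1d}{\Omega_{12}d}=-\tfrac14b .
\end{align*}
The left side of \eqref{eqn:quartic} thus gives $\frac34(3b-2b')-\frac14b$, and its right side gives $\frac1{12}\cdot\frac52\tr(B^2)$. Hence $2b-\frac32b'=-\frac{5x}{144}$, which yields $b'$. The third number follows from \eqref{eqn:SS}.

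Set $v^r\coloneqq v_{\alpha^r\otimes\alpha^r}$. We claim that $v^r$ and $v_B$ are primitive, that is, orthogonal to every $\alpha\in H^1(X,T)$. As a class in $H^{2,2}(X)$, the tensor $B$ is proportional to $c_2(X)$. On primitive $3$-forms, complete contraction is proportional to the wedge product. We must therefore show that $d\in H^{3,1}(X)$ has zero cup product with the classes $(\alpha^r)^2\alpha\bar\sigma$ and $c_2(X)\alpha\bar\sigma$.

The first class lies in the subalgebra $\SH$ generated by $H^2(X,\C)$. So does the second. Indeed, multiplication by $c_2(X)$ commutes with the action of $\mathfrak{so}(H^2(X,\C))$ on cohomology (see \cite[Section~2]{gklr}), the class $\alpha\bar\sigma$ lies in the traceless part of $\Sym^2H^2(X,\C)$, and this irreducible representation occurs only once in $H^8(X,\C)$ because $h^{6,2}(X)=1$. Now $\SH^{3,5}$ has dimension $t$, hence equals $\sigma H^{1,5}(X)$, and $\sigma d=0$. This proves the claim.

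By Proposition~\ref{prop:HR}, the pairing is positive definite on the real span of $v_B$ and the $v^r$. In particular, $x\le\frac9{16}$. By \eqref{eqn:quartic}, we have $\pr{v^r}{v^r}=\frac1{12}$. Hence $v_Q=-\frac1{t+6}\sum_r v^r$ has norm at most $\sqrt3\,\beta$, and we conclude with the Cauchy--Schwarz inequality.
\end{proof}

\begin{coro}\label{coro:a}
If $m\ge1$, then $\frac{3(m+14)}{2(m+39)}\le\int_X\sqrt{\td_X}\le\frac{16}{23}$. In particular, $m\le 7$.
\end{coro}

\begin{proof}
We have shown that $\frac{4m+6}{3m+42}\le x\le\frac9{16}$. Now use \eqref{eqn:RR}.
\end{proof}

\section{Classes with values in the bundle of highest weight $(3,1,1)$}

\subsection{Construction of the classes}
Let $W$ be the bundle of $5$-tensors $u_{ab,ijk}$ that are symmetric in $a,b$ and antisymmetric in $i,j,k$. Let $C$ be the sum of the six transpositions exchanging one of $a,b$ with one of $i,j,k$. By Pieri's rule, $W$ is the sum of two Schur functors, with partitions $(3,1,1)$ and $(2,1,1,1)$, on which $C$ acts by $2$ and $-3$. The first one consists of the tensors whose antisymmetrization in $b,i,j,k$ vanishes. Let $V$ be its traceless part. The partition $(3,1,1)$ being its own transpose, $V$ is the irreducible bundle with this highest weight.

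Say that a tensor $u$ with values in $W$ is \emph{admissible} if $u_{ai,ajk}$ is antisymmetric in $i,j,k$. We then set
$$
\gamma(u)_{ijk}\coloneqq3u_{aa,ijk}+6u_{ai,ajk}.
$$
For an antisymmetric $3$-tensor $\varphi$, set $\iota(\varphi)\coloneqq(C+3)(\delta\otimes\varphi)$. We have $\pr u{\iota(\varphi)}=\pr{\gamma(u)}\varphi$. The two traces of $\iota(\varphi)$ are $-12\varphi$ and $-4\varphi$, so $\gamma(\iota(\varphi))=-60\varphi$.

The operator $C$ preserves admissibility, and an admissible tensor with $Cu=2u$ satisfies $u_{aa,ijk}=3u_{ai,ajk}$. Such a tensor is therefore traceless as soon as $\gamma(u)=0$. It follows that the projection to $V$ of an admissible tensor $u$ is
$$
[u]\coloneqq\tfrac15(C+3)u+\tfrac1{60}\iota(\gamma(u)),
$$
and that
\begin{equation}\label{eqn:proj}
\pr{[u]}{[u']}=\tfrac35\pr u{u'}+\tfrac15\pr u{Cu'}+\tfrac1{60}\pr{\gamma(u)}{\gamma(u')}.
\end{equation}

For $L\in\{N,K\}$, we set
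\begin{equation}\label{eqn:dot}
(L\cdot f)_{ab,ijk}\coloneqq L_{ab,il}f_{ljk}+L_{ab,jl}f_{lki}+L_{ab,kl}f_{lij}.
\end{equation}

\begin{lemm}\label{lemm:traces}
Let $S$ be a symmetric traceless $2$-tensor. The tensors $S\otimes f$, $N\cdot f$, and $K\cdot f$ are admissible, with
$$
\gamma(S\otimes f)=6Sf,\qquad\gamma(N\cdot f)=15Bf,\qquad\gamma(K\cdot f)=-2f .
$$
Moreover, $C(N\cdot f)=2N\cdot f$.
\end{lemm}

\begin{proof}
The two traces of $S\otimes f$ are $0$ and $Sf$. By Lemma~\ref{lemm:d}, those of $K\cdot f$ are $0$ and $(-\frac16-\frac1{12}-\frac1{12})f$.

We have $2N_{ab,il}f_{ljk}=f_{aie}f_{ble}f_{ljk}+f_{bie}f_{ale}f_{ljk}$. Antisymmetrization in $b,i,j,k$ kills the first term by the Jacobi identity. It kills the second because that term changes sign under the even permutation $(bj)(ik)$. Hence $C(N\cdot f)=2N\cdot f$. The first trace of $N\cdot f$ is $3Bf$ by \eqref{eqn:N}. The second is a multiple of $Bf$ by Lemma~\ref{lemm:lie}(c), so it equals $Bf$.
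\end{proof}

We define real classes in $H^3(X,V)$ by
$$
u_0\coloneqq[N\cdot f],\qquad u_1\coloneqq[B^\circ\otimes f],\qquad u_2\coloneqq[Q\otimes f],\qquad w_d\coloneqq[K\cdot f],
$$
where $d$ runs over our basis of $H^1(X,\bigwedge^3_0T)$.

\subsection{Primitivity}

\begin{prop}\label{prop:prim}
The classes $u_0$, $u_1$, $u_2$, and $w_d$ are primitive.
\end{prop}

\begin{proof}
We must show that every $U\in H^1(X,V)$ is orthogonal to the tensors $S\otimes f$, $N\cdot f$, and $K\cdot f$. We may assume that $U$ is real. The tensor
$$
A_{abc,jk}\coloneqq U_{ab,cjk}+U_{bc,ajk}+U_{ca,bjk}
$$
is symmetric in $a,b,c$ and antisymmetric in $j,k$. For $u$ with values in $W$, we have $\pr Au=\pr Uu+\frac13\pr{CU}u=\frac53\pr Uu$, so we may work with $A$ instead of $U$.

Consider the following real tensors of degree $2$:
$$
M_{abcg,jk}\coloneqq A_{abc,jl}f_{gkl},\qquad R_{abc,e}\coloneqq A_{abc,jk}f_{jke},\qquad E_{ab,el}\coloneqq A_{abc,jl}f_{cje}.
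$$
Let $M^+$ be the average of $M$ over the permutations of $a,b,c,g$ and of $j,k$. Let $E^t$ be obtained from $E$ by exchanging $e$ and $l$, and set $E^+\coloneqq\frac12(E+E^t)$. We have
$$
8\pr{M^+}{M^+}=\pr M{M+(jk)M+3(cg)M+3(cg)(jk)M}.
$$
The four terms are as follows, the second and third being rewritten with Lemma~\ref{lemm:lie}(a):
\begin{align*}
\pr MM&=\pr A{B_5A},&\pr M{(jk)M}&=\pr RR-\pr A{\Omega_{45}A},\\
\pr M{(cg)M}&=\pr EE-\pr A{\Omega_{35}A},&\pr M{(cg)(jk)M}&=\pr E{E^t}.
\end{align*}
By Lemma~\ref{lemm:lie}(d), we have $\pr A{B_5A}=3\pr A{\Omega_{35}A}+\pr A{\Omega_{45}A}$. Hence
\begin{equation}\label{eqn:sumrule}
8\pr{M^+}{M^+}=\pr RR+6\pr{E^+}{E^+}.
\end{equation}

The three tensors in \eqref{eqn:sumrule} are images of $U\otimes f$ by parallel maps. They are primitive, because $V\otimes\Sym^3T$ contains no trivial representation. By Proposition~\ref{prop:HR}, the pairing in degree $2$ is positive definite on real primitive $6$-tensors and negative definite on real primitive $4$-tensors. Therefore, $R=0$ and $E^+=0$.

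It follows that $\pr A{S\otimes f}=S_{ab}R_{abi,i}=0$. For $L\in\{N,K\}$, we get
$$
\pr A{L\cdot f}=L_{ab,il}R_{abi,l}+2L_{ab,kl}E_{ab,lk}=0,
$$
because $L$ is symmetric in its last two indices.
\end{proof}

\subsection{The Gram matrix}

\begin{theo}\label{theo:gram}
The Gram matrix of the $m+3$ classes $u_0,u_1,u_2,w_d$ is positive semidefinite. Its entries are given by
$$
\renewcommand{\arraystretch}{1.4}
\bigl(\pr{u_r}{u_s}\bigr)=\begin{pmatrix}
\frac3{16}y&\frac18(y-x)&-\frac34\beta x\\
\frac18(y-x)&\frac1{20}(3-4x+y)&\frac3{10}\beta(3-x)\\
-\frac34\beta x&\frac3{10}\beta(3-x)&\frac35\beta(1+3\beta)
\end{pmatrix}
$$
and, for $d'\neq d$, by
\begin{gather*}
\pr{w_d}{w_d}=\tfrac1{12},\qquad\pr{w_d}{w_{d'}}=\tfrac1{60},\qquad\pr{w_d}{u_0}=\tfrac5{72}x,\qquad\pr{w_d}{u_1}=\tfrac1{20}-\tfrac{23}{180}x,\\
\pr{w_d}{u_2}=\tfrac65\pr{v_Q}{v_B}-\tfrac3{10}\beta\le\tfrac1{10}\beta\bigl(2\sqrt{9-16x}-3\bigr).
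\end{gather*}
\end{theo}

\begin{proof}
The first statement follows from Propositions~\ref{prop:HR} and~\ref{prop:prim}. We compute the entries with \eqref{eqn:proj} and Lemma~\ref{lemm:traces}. Below, $S$ and $S'$ stand for $B^\circ$ or $Q$.

\smallskip
\noindent{\it The products $\pr{u_r}{u_s}$.} We have $\pr{S\otimes f}{S'\otimes f}=\tr(SS')$ and $\pr{S\otimes f}{C(S'\otimes f)}=6\tr(SS'B)$. Since $S_{ab}N_{ab}=SB$, we also have $\pr{N\cdot f}{S\otimes f}=3\tr(SB^2)$. Hence
$$
\pr{[S\otimes f]}{[S'\otimes f]}=\tfrac35\tr(SS')+\tfrac95\tr(SS'B),\qquad\pr{u_0}{[S\otimes f]}=\tfrac92\tr(SB^2),
$$
and these traces are evaluated with \eqref{eqn:Q}.

By Lemma~\ref{lemm:lie}(a), we have $(N_{ab})_1(N_{ab})_2=\Omega_{12}^2-\frac14B_1\Omega_{12}$. This operator sends $f$ to $\frac18B^2f$, because $\Omega_{12}f=\frac12Bf$. With \eqref{eqn:N}, we obtain
$$
\pr{N\cdot f}{N\cdot f}=\bigl(3\cdot\tfrac34+6\cdot\tfrac18\bigr)\tr(B^3)=3\tr(B^3).
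$$
Hence $\pr{u_0}{u_0}=(3+\frac{225}{60})\tr(B^3)=\frac3{16}y$.

\smallskip
\noindent{\it The products $\pr{w_d}{u_r}$.} By Lemma~\ref{lemm:lie}(d),
\begin{equation}\label{eqn:Kff}
(K\cdot f)_{ab,ijk}f_{njk}=d_{abe}\bigl((B_3+2\Omega_{23})d\bigr)_{ein}=d_{abe}\widehat d_{ein},
\end{equation}
where $\widehat d\coloneqq(2B_3+B_2-B_1)d$. Using \eqref{eqn:SS} and Proposition~\ref{prop:v}, we obtain
\begin{align*}
\pr{K\cdot f}{S\otimes f}&=3\pr{v_S}{v_B},\\
\pr{K\cdot f}{C(S\otimes f)}&=6\pr{S_2d}{\widehat d\,}=-\tfrac12\tr(SB)-3\pr{v_S}{v_B},\\
\pr{K\cdot f}{N\cdot f}&=3\pr{\Omega_{23}d}{\widehat d\,}=6\pr{B_1d}{B_1d}-3\pr{B_1d}{B_2d}=-\tfrac x{72}.
\end{align*}
Therefore,
$$
\pr{w_d}{[S\otimes f]}=\tfrac65\pr{v_S}{v_B}-\tfrac3{10}\tr(SB),\qquad\pr{w_d}{u_0}=-\tfrac x{72}+\tfrac x{12},
$$
and we apply Proposition~\ref{prop:v} once more.

\smallskip
\noindent{\it The products $\pr{w_d}{w_{d'}}$.} Here we allow $d=d'$. By \eqref{eqn:Kff},
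$$
\pr{K\cdot f}{K'\cdot f}=9\nu_2-3\nu_1 .
$$
Next, $\frac16\pr{K\cdot f}{C(K'\cdot f)}$ is the sum of the nine terms $p_{rs}$ obtained by multiplying the $r$-th summand of \eqref{eqn:dot} by the $s$-th summand of
$$
(K'\cdot f)_{ib,ajk}=K'_{ib,an}f_{njk}+K'_{ib,jn}f_{nka}+K'_{ib,kn}f_{naj}.
$$
\begin{itemize}
\item By definition, $p_{11}=\theta_2$.
\item In $p_{12}$, $p_{13}$, $p_{21}$, and $p_{31}$, the two copies of $f$ act by $\Omega$ on two indices of a single vertex of the tetrahedron. By Lemma~\ref{lemm:lie}(d), each of these terms equals $\theta_2-\frac12\theta_1$.
\item Applying \eqref{eqn:triangle} to $K$ and to $K'$ gives $p_{23}=p_{32}=\frac1{144}$.
\item In $p_{22}=p_{33}$, write $f_{lki}f_{nka}=f_{kin}f_{kal}+f_{kia}f_{kln}$. By \eqref{eqn:triangle}, the first summand contributes $\frac1{144}$. The second contributes $-\frac1{144}$ if $d=d'$, and $0$ otherwise.
\end{itemize}
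By Lemma~\ref{lemm:values}, the pair $\bigl(\pr{K\cdot f}{K'\cdot f},\pr{K\cdot f}{C(K'\cdot f)}\bigr)$ is thus $(\frac16,-\frac5{12})$ if $d=d'$, and $(-\frac18,\frac18)$ otherwise. The last term of \eqref{eqn:proj} is $\frac1{15}$ in both cases. This gives $\frac1{12}$ and $\frac1{60}$.
\end{proof}

\begin{rema}
The known sixfolds give an independent check of these computations. Their Hodge and Chern numbers (see \cite{gklr, bs}) give the following values.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccc}
&t&m&x&y\\ \hline
\KKK^{[3]}&21&1&2/9&4/81\\
\Kum_3&5&1&1/2&5/24\\
\OG&6&6&1/2&1/4
\end{array}
$$
For $\KKK^{[3]}$ and $\OG$, there is equality in Proposition~\ref{prop:bessel}. This forces the linear relation $u_0+\frac14u_1=\frac{15}{4(m+14)}\sum_dw_d$, which agrees with the entries above. For $\Kum_3$, the Gram determinant vanishes when $\pr{w_d}{u_2}$ equals its upper bound.
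\end{rema}

\section{Proof of Theorem~\ref{theo:main}}\label{sec:proof}

By Theorem~\ref{theo:known}, it is enough to prove the first statement. Assume $9\le t\le20$ and set $s\coloneqq6/(t+6)$, so that $\beta=(1-s)/6$. By \eqref{eqn:BS} and Proposition~\ref{prop:bessel},
\begin{equation}\label{eqn:range}
\frac{4m+6}{3m+42}\le x\le s\le\frac25 .
\end{equation}
For $m=1,2,3,4$, the left side is $\frac29,\frac7{24},\frac6{17},\frac{11}{27}$. Since $\frac{11}{27}>\frac25$, we have $m\le3$.

We estimate in two ways the square of the class
$$
\xi\coloneqq u_0+\tfrac{14}5u_1-\tfrac52u_2 .
$$

\smallskip
\noindent{\it Lower bound.} Assume first $m\ge1$. Using Theorem~\ref{theo:gram} and the inequalities $\beta\le\frac{1-x}6$ and $2\sqrt{9-16x}-3\le\frac12(7-16x)$, we obtain
$$
\pr{w_d}\xi\ge\frac7{50}-\frac{173}{600}x-\frac{(1-x)(7-16x)}{48}.
$$
The right side is a concave function of $x$ which exceeds $0.017$ at $x=\frac29$ and at $x=\frac25$. Hence $\pr{w_d}\xi\ge0.017$ for each $d$. The square of $\sum_dw_d$ is $m(m+4)/60$, so the Cauchy--Schwarz inequality gives
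\begin{equation}\label{eqn:lower}
\pr\xi\xi\ge\frac{60m}{m+4}(0.017)^2 .
\end{equation}
By Theorem~\ref{theo:gram}, this also holds when $m=0$.

\smallskip
\noindent{\it Upper bound.} Theorem~\ref{theo:gram} gives, with exact decimal coefficients,
$$
\pr\xi\xi=1.2795\,y-(2.268-7.95\,\beta)x+1.176-8.85\,\beta+11.25\,\beta^2 .
$$
By \eqref{eqn:RR} and \eqref{eqn:chi},
$$
576y\le(2-x)(3t+m)-240+696x .
$$
Substituting, we bound $\pr\xi\xi$ by an affine function of $x$ whose slope is at least
$$
\frac{1.2795}{576}(693-3t)-2.268+\frac{7.95\,t}{6(t+6)} .
$$
This expression is concave in $t$ and positive at $t=9$ and $t=20$, so the slope is positive. We may therefore replace $x$ with $s$, and we obtain
\begin{equation}\label{eqn:upper}
\pr\xi\xi\le\Phi_t+\frac{1.2795}{576}\,m(2-s),
\end{equation}
where
$$
\Phi_t\coloneqq\frac{1.2795}{576}\Bigl(\frac{36}s-294+714s\Bigr)+0.0135-0.093\,s-1.0125\,s^2 .
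$$
The numbers $-10^4\,\Phi_t$, rounded down, are the following.
$$
\begin{array}{c|cccccccccccc}
t&9&10&11&12&13&14&15&16&17&18&19&20\\ \hline
&44&88&121&144&158&162&157&144&124&97&63&24
\end{array}
$$

\smallskip
\noindent{\it End of the proof.} We compare \eqref{eqn:lower} and \eqref{eqn:upper}, using the lower bound on $s$ in \eqref{eqn:range}. For $m=0,1,2,3$, we find that $-10^4\,\Phi_t$ is at most $0$, $5$, $19$, $36$ respectively. The table excludes $m\le2$. If $m=3$, then $s\ge\frac6{17}$, that is, $t\le11$, and the table gives a contradiction again. \qed

\medskip
The theorem gives the criterion asked for in the introduction.

\begin{coro}
A projective \hk\ sixfold $X$ is of $\KKK^{[3]}$-type in each of the following cases:
\begin{itemize}
\item[\rm(a)] $X$ belongs to a polarized family with at least $8$ moduli;
\item[\rm(b)] $X$ is a resolution of a singular normal projective variety $Z$ with $b_2(Z)\ge10$.
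\end{itemize}
\end{coro}

\begin{proof}
The polarized deformation space of $X$ has dimension $b_2(X)-3$, which gives (a). In case (b), the variety $Z$ has canonical, hence rational, singularities, so $H^2(Z,\C)$ injects into $H^2(X,\C)$. The image contains no ample class, because some curve is contracted. Hence $b_2(X)\ge11$.
\end{proof}

\begin{rema}\label{rema:910}
Our inequalities cannot exclude $b_2(X)\in\{9,10\}$. Take $m=h^{1,2}=0$, $x=\frac25$, and $(t,y)=(7,\frac18)$ or $(8,\frac2{15})$. These values satisfy \eqref{eqn:RR}, \eqref{eqn:chi}, and \eqref{eqn:BS}, and the matrix of Theorem~\ref{theo:gram} is positive definite.
\end{rema}

\appendix
\section{The invariants $x$ and $y$ and Chern numbers}\label{appendix}

We prove \eqref{eqn:RR} by the standard computation of characteristic numbers as Rozansky--Witten invariants (compare \cite{hs}).

Identify $H^{2k}(X,\Omega_X^{2k})$ with the space of symmetric $2k$-tensors of degree $2k$, and let $p_k$ be the symmetrization of $\tr(F_{a_1}\cdots F_{a_{2k}})$. The Chern character is given by the traces of the powers of the Atiyah class, and our trace is the opposite of the usual one because $T$ is odd. Hence there is a nonzero constant $c$ such that
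$$
s_{2k}\coloneqq(2k)!\ch_{2k}(X)=-c^kp_k .
$$
Since $\bigwedge^6T$ has rank $1$, integration on $H^6(X,\Omega_X^6)$ is a nonzero multiple of the sum $I$ of the $15$ complete contractions of a symmetric $6$-tensor.

We have $p_1=-B$. By Lemma~\ref{lemm:lie}(c), the six contractions of two indices of $p_2$ add up to $5B^2$, and its three complete contractions add up to $\frac52\tr(B^2)$. Hence
\begin{align*}
I(p_1^3)&=-1-6\tr(B^2)-8\tr(B^3),\\
I(p_1p_2)&=-\tfrac52\tr(B^2)-10\tr(B^3).
\end{align*}
Among the $15$ chord diagrams with three chords, $5$, $6$, $3$, and $1$ have respectively $0$, $1$, $2$, and $3$ crossings. By Lemma~\ref{lemm:lie}(a) and (c), they contribute to $I(p_3)$ the multiples $1$, $\frac12$, $\frac14$, and $0$ of $-\tr(B^3)$. Thus $I(p_3)=-\frac{35}4\tr(B^3)$.

Since $s_2=-2c_2$, $s_4=2c_2^2-4c_4$, and $s_6=-2c_2^3+6c_2c_4-6c_6$, there is a constant $\lambda$ such that
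\begin{gather*}
\int_Xc_2^3=\lambda\Bigl(1-x+\frac{2y}9\Bigr),\qquad\int_Xc_2c_4=\lambda\Bigl(\frac12-\frac{11x}{12}+\frac{7y}{18}\Bigr),\\
\int_Xc_6=\lambda\Bigl(\frac16-\frac{7x}{12}+\frac{23y}{36}\Bigr).
\end{gather*}
The Hirzebruch--Riemann--Roch theorem and the expansion of $\sqrt{\td_X}$ (see \cite[Section~2]{fwwz}) then give
\begin{align*}
60480\,\chi(X,\cO_X)&=\int_X(10c_2^3-9c_2c_4+2c_6)=\frac{35}{12}\lambda(2-x),\\
60480\,\chi(X,\Omega^1_X)&=\int_X(60c_2^3-306c_2c_4-492c_6)=-\frac{35}{12}\lambda(60-174x+144y),\\
967680\int_X\sqrt{\td_X}&=\int_X(31c_2^3-44c_2c_4+16c_6)=\frac{35}3\lambda .
\end{align*}
Since $\chi(X,\cO_X)=4$, the relations \eqref{eqn:RR} follow.

\end{document}
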